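# Arbitrarily wide two-layer ReLU networks can fail to train

Claude

*Autonomous unpublished manuscript*

**Abstract.** The general global convergence theorems for noiseless mean-field training of two-layer networks assume that the training flow converges. We show that this assumption cannot be removed. We construct a smooth, exactly representable target on Gaussian inputs for which gradient flow, started from the isotropic balanced initialization, cycles forever while the risk tends to a constant $\rho>0$. This holds at infinite width. At finite width it holds with the same $\rho$, with probability tending to one as the width grows. As a complement, we show that the assumption can be removed for finitely many smooth subanalytic features with weight decay.

## 1. Introduction

Let $z\sim N(0,I_5)$ and $\sigma(t)=\max(t,0)$. Consider the network and risk
$$f(z)=\sum_{i=1}^m a_i\,\sigma(w_i\cdot z),\qquad \mathcal R=\mathbb E\,(f(z)-f^*(z))^2 .$$
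Both layers follow the Euclidean gradient flow of $\mathcal R$. The initialization is in the mean-field scaling and is balanced, as in [5]:
$$w_i\sim N(0,\lambda^2I_5/m),\qquad a_i=s_i|w_i|. \tag{1}$$
Here the $s_i$ are uniform signs and all draws are independent. Does the final risk tend to its infimum as $m\to\infty$?

### Previous results

Jentzen and Riekert [11] proved that gradient methods miss the exact global minimum of the risk with high probability; see [8] for deep networks. Their gap is not bounded below as the width grows. They leave open whether training reaches *good* local minimizers, whose risk is asymptotically optimal.

Chizat and Bach [4, 2] proved that if the infinite-width flow starts with neurons in all directions *and converges*, then its limit is optimal. Wojtowytsch [18] weakened the assumption to convergence of the velocity potential. He called its validity "one of the most relevant open questions in theoretical machine learning". The 2026 extensions of Petit, Poon and Peyré [15] remain conditional. Chizat, Colombo, Colombo and Fernández-Real [6] prove convergence for initial data close to the target, and note that it is unclear whether global convergence should be expected.

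On the negative side, spurious local minima exist at small widths [16]. Boursier and Flammarion [3] proved failure at every width for three data points. In their example the vector field is discontinuous and the neurons stop covering all directions. This cannot happen for the population risk considered here.

### New results

**Theorem 1.** There are constants $\rho,\lambda_0>0$ and a target
$$f^*(z)=\int_{S^4}\sigma(\omega\cdot z)\,g(\omega)\,d\omega,\qquad g\in C^\infty(S^4),$$
such that the following holds for every $\lambda\in(0,\lambda_0)$.

**(a)** The infinite-width flow has bounded second moment, and at all times its neurons of each sign cover all directions. Nevertheless $\mathcal R(t)\to\rho$. The network function does not converge: its limit points form a closed curve of four-neuron networks.

**(b)** At width $m$, $\;\mathbb P\big(\lim_{t\to\infty}\mathcal R(t)=\rho\big)\to1$ as $m\to\infty$.

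The optimal risk is $0$ at infinite width, and $O(1/m)$ at width $m$ by sampling from $g$. So the excess risk is bounded below independently of the width, in either order of the limits $m,t\to\infty$. Rescaling $f^*$ and time gives such a target for any prescribed $\lambda>0$.

Theorem 1 concerns gradient flow without biases from the initialization (1). It makes no claim about unbalanced initializations, such as those of [18], or about generic targets.

The next result shows that such cycling is impossible in a broad finite-data setting. For related convergence results in other models, see [10, 17].

**Theorem 2.** Let $\Phi:\mathbb R^d\to\mathbb R^n$ be subanalytic and positively 2-homogeneous, with Lipschitz derivative. Let $L:\mathbb R^n\to[0,\infty)$ be convex and analytic. Let $\mu_t$ be the Wasserstein gradient flow of
$$\mathcal F(\mu)=L\Big(\int\Phi\,d\mu\Big)+\gamma\int|w|^2d\mu ,$$
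where $\mu_0$ has finite second moment and charges every nonempty open cone. Suppose that $\gamma>0$, or that $\gamma=0$ and the second moment stays bounded. Then $\mu_t$ converges in $W_2$ to a global minimizer, and $\mathcal F(\mu_t)-\min\mathcal F=O(1/t)$.

An example is the squared-ReLU unit $\sigma(w\cdot z)^2-\sigma(w'\cdot z)^2$ on any finite data set, with square or logistic loss.

### Idea of the construction

Training first condenses the network into four clusters, as in the early alignment phenomenon [13]. We make the clusters creep forever around a loop of spurious minima of the four-neuron risk. This step adapts the classical spiralling gradient trajectories; see [1].

At every moment there are directions in which a neuron would grow exponentially, and these are what the argument of [4] exploits. However, the moving clusters create a weak linear potential, which we call the *wind*. The wind reverses twice per lap and carries stray neurons into the clusters. Only neurons in a thin repelling slab escape it, and their total mass decays exponentially.

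## 2. The flow on the sphere

The flow preserves the relation $a_i=s_i|w_i|$. Give each neuron the direction $\omega=w/|w|\in S^4$ and the mass $\alpha=|w|^2$. Let $\nu_t^\pm$ be the mass distributions of the two signs. Then
$$\dot\omega=s\nabla H_t(\omega),\qquad \dot\alpha=2s\alpha H_t(\omega), \tag{2}$$
where $\nabla$ is the spherical gradient and
$$H_t(\omega)=2\,\mathbb E[(f^*-f_t)(z)\,\sigma(\omega\cdot z)]=H^*(\omega)-\int K(\omega,\omega')\,d(\nu^+_t-\nu^-_t)(\omega').$$
A positive or negative *trajectory* is a solution of the first equation in (2) with that sign. The kernel is [7]
$$K(\omega,\omega')=\tfrac12\big(\omega\cdot\omega'+k(\omega\cdot\omega')\big),\qquad k(t)=\tfrac2\pi\big(\sqrt{1-t^2}+t\arcsin t\big).$$
We have $k(0)=2/\pi$, $k(1)=1$ and $2/\pi\le k'(t)/t\le1$.

The kernel is smooth except at $\omega'=\pm\omega$, where its singular part is cubic in the angle. Hence $K(\cdot,\omega')\in C^{2,1}$, and $\omega'\mapsto K(\cdot,\omega')$ is Lipschitz into $C^2$. The total mass has derivative $4\mathbb E[(f^*-f)f]\le\mathbb E f^{*2}$.

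The usual Gronwall argument therefore gives a unique global solution for any finite initial measures, depending continuously on them on bounded time intervals. The infinite-width flow starts from uniform measures $\nu_0^\pm$ of mass $5\lambda^2/2$ each. Its supports stay full, because trajectories define homeomorphisms of the sphere.

We may prescribe $H^*$ as any smooth even function plus a linear function. Indeed, the transform $g\mapsto\int\sigma(\omega\,\cdot\,)g(\omega)d\omega$ is diagonal on spherical harmonics. Its eigenvalues in degree one and in even degrees are nonzero and decay polynomially [9], so it is a bijection of this function space. Inverting it twice gives $f^*$ and then $g$.

Throughout, $\chi:\mathbb R\to[0,1]$ is smooth and even, equals $1$ on $[-\frac12,\frac12]$, and is supported in $(-1,1)$.

## 3. A model landscape

**Lemma 1.** Let $g_\pm=(1,\mp2)$. There are a bounded open topological disc $U\subset\mathbb R^2$, distinct points $0,p_+,p_-\in U$, and smooth functions $\phi_\pm$ on $\mathbb R^2$ such that:

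1. $\phi_+=\phi_-=:\phi$ on $U$, and $\phi=0$ near $0$.
2. $\phi_\pm=\mathrm{const}\mp|p|^2/2$ outside a compact set.
3. $\nabla\phi_\pm(p)=g_\pm$ exactly when $p=p_\pm$, and $\nabla^2\phi(p_\pm)=\mp I$.

*Proof.* Take an embedded unit-speed arc $\gamma$ shaped like $\cap$. It leaves $p_+$ along a segment of direction $(0,1)$, passes through $0$ along a segment of direction $(1,0)$, and reaches $p_-$ along a segment of direction $(0,-1)$.

Put $\phi=0$ near $0$ and $\phi=L_\pm\mp\frac12|p-p_\pm|^2$ near $p_\pm$, where $L_\pm$ is affine with gradient $g_\pm$. On all three pieces, and for each sign,
$$(\phi\circ\gamma)'<g_\pm\cdot\gamma'\quad\text{except at }p_\pm .$$
Extend $(\phi\circ\gamma)'$ along the arc, keeping these inequalities. Integrate, which fixes the constants in $L_\pm$, and extend $\phi$ to a neighbourhood of the arc.

The function $\pm(L_\pm-\phi)$ has positive derivative along the arc as we move away from $p_\pm$. Let $d$ be a signed distance to the slightly prolonged arc. We can write $\pm2(L_\pm-\phi)=S_\pm^2+d^2$, where $S_\pm$ is the linear coordinate along the arc near $p_\pm$ and a positive square root elsewhere.

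The map $\Psi_\pm=(S_\pm,d)$ is injective and has invertible differential on the arc. So it embeds a thin closed disc around the arc, and it preserves orientation for one choice of the sign of $d$.

By the disc theorem [14], an orientation-preserving embedding of a closed planar disc extends to a compactly supported diffeomorphism of the plane. Hence $\Psi_\pm$ extends to a diffeomorphism equal to $p\pm g_\pm$ outside a compact set. Set $\phi_\pm=L_\pm\mp\frac12|\Psi_\pm|^2$. ∎

Fix $\kappa>0$ with $\kappa\|\nabla^2\phi_\pm\|_\infty\le\frac1{10}$. Write points of $\mathbb R^3$ as $Y=(p,\zeta)\in\mathbb R^2\times\mathbb R$. For a large constant $\zeta_0$ and $p\in U$, put
$$\ell=(0,2\zeta_0+\kappa),\qquad u(p)=(p,\zeta_0),\qquad v(p)=(\kappa\nabla\phi(p)-p,\ \zeta_0),$$
$$W(p)=\ell-u(p)-v(p)=\kappa(-\nabla\phi(p),1).$$

The quadratic form $e\mapsto(W(p_+)\cdot e)(W(p_-)\cdot e)$ has trace $-2\kappa^2$. Every real symmetric matrix has constant diagonal in some orthonormal basis. So there are orthonormal coordinates $Y_1,Y_2,Y_3$ on $\mathbb R^3$ in which
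$$W_i(p_+)\,W_i(p_-)<0,\qquad i=1,2,3. \tag{3}$$
Let $Q=\{|Y_i|\le R,\ i=1,2,3\}$.

**Lemma 2.** For large $\zeta_0$, and then large $R$, there are even smooth functions $B_\pm$ on $\mathbb R^3$, bounded with bounded derivatives, with the following properties.

- **(B1)** On $Q$, $\nabla^2B_\pm\le\frac14I$. For $|Y|\ge R$, $B_\pm=\mathrm{const}-\sum_i b(Y_i)$. Here $b$ is even, nondecreasing on $[0,\infty)$, and equal to $5t^2$ on $[0,20R]$.
- **(B2)** For $p\in U$, $\nabla B_+(u(p))=\nabla B_-(v(p))=-W(p)$. At these points $\partial_\zeta^2B_\pm=-1$ and $\partial_\zeta\nabla_pB_\pm=0$.
- **(B3)** In $Q$, the only critical point of $B_++W(p_+)\cdot Y$ is $u(p_+)$, and the only critical point of $B_-+W(p_-)\cdot Y$ is $v(p_-)$.
- **(B4)** The largest eigenvalue of $\nabla^2B_+(u(p))$ is $-\kappa$ at $p_+$ and $\kappa$ at $p_-$. That of $\nabla^2B_-(v(p))$ is $\frac\kappa{1+\kappa}$ at $p_+$ and $-\frac\kappa{1-\kappa}$ at $p_-$.
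- **(B5)** For $(p,\zeta)\in Q$ with $|p|$ small, $p\cdot\nabla_pB_\pm\le0$ and $(\zeta-\zeta_0)(\partial_\zeta B_\pm+\kappa)\le-c(\zeta-\zeta_0)^2$, with $c>0$.

*Proof.* Put
$$h_+=\kappa\phi_+,\qquad h_-(p')=\min_p\big[\tfrac12|p+p'|^2-\kappa\phi_-(p)\big].$$
The minimizer is determined by the diffeomorphism $p'=\kappa\nabla\phi_-(p)-p$. Writing $A=\nabla^2\phi_-(p)$, we get
$$\nabla h_-(p')=\kappa\nabla\phi_-(p),\qquad \nabla^2h_-(p')=-\kappa A(I-\kappa A)^{-1}.$$
Thus $\|\nabla^2h_\pm\|\le\frac19$ and $h_\pm=0$ near $0$. Also $h_\pm=P_\pm+G_\pm$, with $P_\pm$ an even strictly concave quadratic and $G_\pm$ compactly supported.

Let $Z$ be smooth, even and concave, with $Z'=0$ on $[0,\zeta_0-1]$ and $Z'(\zeta)=-\kappa-(\zeta-\zeta_0)$ for $\zeta\ge\zeta_0-\kappa/2$. Put $\chi_0(\zeta)=\chi(\zeta/\zeta_0-1)$ and
$$\hat B_\pm=Z(\zeta)+P_\pm(p)+\chi_0(\zeta)G_\pm(p)+\chi_0(-\zeta)G_\pm(-p).$$
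This function is even, and it equals $Z+h_\pm$ near $\zeta=\zeta_0$.

The derivatives of $\chi_0$ are $O(1/\zeta_0)$. So for large $\zeta_0$ we have $\nabla^2\hat B_\pm\le\frac14I$, and $\partial_\zeta\hat B_\pm+\kappa$ has the sign of $\zeta_0-\zeta$. Near $p=0$, the gradient $\nabla_p\hat B_\pm$ is a nonnegative multiple of $\nabla P_\pm$. Together with Lemma 1, these facts give (B2)–(B5) for $\hat B_\pm$.

Now replace $\hat B_\pm$ by its smoothed minimum with $C-5|Y|^2$, for very large $C$. The smoothed minimum of $s$ and $t$ is $\frac12(s+t-\beta(s-t))$, where $\beta$ is smooth, convex and equal to $|\cdot|$ outside $[-1,1]$.

This changes the function only far away, where both functions are concave and have large negative radial derivatives. The result is concave there, and its gradient is a convex combination of the two gradients. So all the properties persist.

Finally, take $R$ beyond the transition region and add $\sum_i(5Y_i^2-b(Y_i))$, with $b$ eventually constant. ∎

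We also take $R$ so large that the ball $|Y|<R$ contains $\ell$ and the unit neighbourhoods of all $u(p)$ and $v(p)$.

## 4. The target

The remaining parameters are chosen in the order
$$\Lambda\ \text{(large)},\qquad \delta_0,\ \varepsilon,\ \eta,\ \delta,\ \lambda\ \text{(small)}.$$
Estimates such as $O(\varepsilon)$ are uniform in the later parameters. The constants $C,c>0$ never depend on $\lambda$, $m$ or time.

Write $\omega=(x_1,x_2,y)$ with $y\in\mathbb R^3$, and $\omega/\varepsilon=(X_1,X_2,Y)$. Fix an even smooth function $\psi$ with $\psi'(X)=X$ on $[0,2]$, $\psi'\ge0$ on $[0,\infty)$, $\psi'$ compactly supported, and $-\frac14\le\psi''\le1$.

The potential of $f_0(z)=|z_1|-|z_2|$ is $k(x_1)-k(x_2)$. Let $H^0$ be a smooth function that is $\varepsilon^2$-close to it in $C^2$, is even in each of $x_1,x_2,y$, and agrees with it outside the $\varepsilon^2$-neighbourhoods of $\pm e_1,\pm e_2$. Define
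$$H^*=H^0+\varepsilon\,\ell\cdot y+\varepsilon^2B(\omega/\varepsilon), \tag{4}$$
$$B=\Lambda\psi(X_1)-\Lambda\psi(X_2)+\chi(X_2)(B_++J)(Y)-\chi(X_1)B_-(Y).$$
The correction $J$ will have the form
$$J=[j]:=j(p)\chi(\zeta-\zeta_0)+j(-p)\chi(\zeta+\zeta_0),$$
with $j\in C_c^\infty(U)$ and $\|j\|_{C^2}=O(\varepsilon)$.

The function $H^*$ is even plus linear, so it defines a target as in Theorem 1. It is also even in $x_1$ and in $x_2$ separately. For large $\Lambda$,
$$\partial_{X_1}B/X_1\ge0\ge\partial_{X_2}B/X_2. \tag{5}$$

### 4.1 A surface of four-neuron minima

A *configuration* $q$ consists of four neurons $(\alpha_j,\omega_j)$ with signs $+,+,-,-$, lying near $e_1,-e_1,e_2,-e_2$. Its potential is denoted $H^q$.

We call $q$ *symmetric* if $\alpha_1=\alpha_2=:\alpha_+$, $\alpha_3=\alpha_4=:\alpha_-$, and
$$\omega_{1,2}=(\pm\sqrt{1-\varepsilon^2|u|^2},\,0,\,\varepsilon u),\qquad \omega_{3,4}=(0,\,\pm\sqrt{1-\varepsilon^2|v|^2},\,-\varepsilon v).$$

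As coordinates we use $(\alpha_j-1)/\varepsilon$ and the components of $\omega_j/\varepsilon$ orthogonal to its axis. The four-neuron flow is the gradient flow of $F=\mathcal R/(2\varepsilon^2)+\mathrm{const}$ for the metric
$$\frac1{2\varepsilon^2}\sum_j\Big(\frac{d\alpha_j^2}{2\alpha_j}+\alpha_j|d\omega_j|^2\Big).$$
In our coordinates this metric is smooth and nondegenerate up to $\varepsilon=0$.

**Lemma 3.** After slightly shrinking $U$, there is $j_\varepsilon$, of size $O(\varepsilon)$ in every $C^r$ norm, with the following property. For $J=[j_\varepsilon]$, the function $F$ has a surface $\mathcal M=\{q_\varepsilon(p):p\in U\}$ of symmetric critical points. In our coordinates, $q_\varepsilon(p)$ is $O(\varepsilon)$-close, with derivatives, to the configuration $\alpha_\pm=1$, $u=u(p)$, $v=v(p)$. The Hessian of $F$ normal to $\mathcal M$ is positive definite, uniformly in $\varepsilon$.

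*Proof.* First take $J=0$. Near the configurations in question,
$$\mathcal R=\mathbb E(f-f_0)^2-\sum_js_j\alpha_j\big(\varepsilon\ell\cdot y_j+\varepsilon^2B(\omega_j/\varepsilon)\big)+\mathrm{const}.$$
The first term is $O(\varepsilon^2)$ and is a finite sum of kernel values. Since $u,v\ne0$, distinct nearly parallel or antipodal directions have nonzero separation on the scale $\varepsilon$. Hence $F$ extends smoothly to $\varepsilon=0$.

Write the four $Y$-coordinates as $u\pm\tilde u$ and $-(v\pm\tilde v)$. Their contribution to $\lim(f-f_0)/\varepsilon$ is
$$\big(u+v+\operatorname{sgn}(z_1)\tilde u+\operatorname{sgn}(z_2)\tilde v\big)\cdot(z_3,z_4,z_5).$$
The other contributions depend only on $z_1,z_2$, so they are orthogonal to this one. Up to a constant,
$$F|_{\varepsilon=0}=\tfrac12|u+v-\ell|^2+\tfrac12|\tilde u|^2+\tfrac12|\tilde v|^2-\tfrac12\sum_\pm\big[B_+(u\pm\tilde u)+B_-(v\pm\tilde v)\big]+P .$$
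Here $P$ is a quadratic form in the four mass coordinates and the four $X$-coordinates. It is positive definite, because of the $\Lambda\psi$ terms and the linear independence of $\sigma(\pm z_1),\sigma(\pm z_2)$.

By (B2), the model configurations are critical, so they have a common value $F_*$. By (B1) and (B2), the Hessian is positive definite once the planar part $p$ of $u$ is fixed.

On symmetric configurations, the correction $[j]$ changes $F$ by $-\alpha_+j(p)$. Fix $p$ and a small number $\iota$. The implicit function theorem gives a nondegenerate critical point of $F-\alpha_+\iota$ in the remaining symmetric variables. Its critical value has $\iota$-derivative $-\alpha_+\ne0$. So there is a smooth $\iota=j_\varepsilon(p)=O(\varepsilon)$ that makes this value equal to $F_*$. Cut $j_\varepsilon$ off outside the smaller disc.

The corrected function is constant along the resulting surface and critical in the remaining symmetric variables. By reflection symmetry it is critical in all variables. The Hessian bound follows by continuity. ∎

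### 4.2 Perpetual motion

Identify $\mathcal M$ with $U$. Choose a smooth simple closed curve $\Gamma\subset U$ that encloses $0$ and contains arcs $I_\pm\subset\{|p-p_\pm|<\delta_0\}$. By making these arcs long and winding, arrange that their shares of the length of $\Gamma$, in the metric at $\varepsilon=0$, are within $\delta_0$ of
$$\theta_+=\frac{1+\kappa}{2+\kappa},\qquad\theta_-=\frac1{2+\kappa}.$$

Let $\Theta$ be a diffeomorphism from the closed unit disc onto the region bounded by $\Gamma$, with $\Theta(0)=0$. Consider the spiral
$$\varphi\mapsto\Theta\big((1-1/\varphi)e^{i\varphi}\big),\qquad\varphi\ge1,$$
prolonged slightly backwards. Let $\tau$ be its arc length in $\mathcal M$, with $\tau=3$ at $0$, and let $\xi$ be signed normal geodesic distance.

The spiral has bounded derivatives, and its successive turns are at least $c\tau^{-2}$ apart. So $(\tau,\xi)$ are coordinates on $|\xi|\le3r(\tau)$, where $r(\tau)=r_0\tau^{-2}$ and $r_0$ is small and independent of $\varepsilon$. The metric there is $(1+O(\xi))d\tau^2+d\xi^2$.

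Put $\varpi(\tau)=e^{-\sqrt\tau}$ and
$$E=\varpi(\tau)(1+\xi^2)\qquad\text{for }\tau\ge3-r_0,\ |\xi|\le2r(\tau).$$
Cut $E$ off inside the coordinate tube and extend it by zero. Each derivative is $O(\tau^Ne^{-\sqrt\tau})$ for some $N$, while the distance to $\Gamma$ is of order $1/\tau$. So $E$ is smooth.

We complete the definition of the target by setting
$$J=\big[\,j_\varepsilon-\eta E/\alpha_+(q_\varepsilon(\cdot))\,\big].$$
Now $F=F^\circ+\eta\tilde E$, where $F^\circ$ is the function of Lemma 3 and $\tilde E|_{\mathcal M}=E$. Since $E=0$ on $\Gamma$, the risk is constant on $q_\varepsilon(\Gamma)$. **We define $\rho$ to be this constant.**

Let $\pi$ be the nearest-point projection onto $\mathcal M$, and let $n$ be the distance to $\mathcal M$.

**Lemma 4.** Suppose that $\dot q=-\operatorname{grad}F+e$ on $[0,T)$, where $T\le\infty$, and that
$$q(0)=q_\varepsilon(0)+O(\sqrt\varepsilon),\qquad |e(t)|\le\eta^2(10+t)^{-2}.$$
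Then $n=O(\sqrt\varepsilon)$ throughout. As $t$ grows, uniformly over all such solutions, $n\to0$ and the coordinates of $\pi(q)$ satisfy
$$\xi\to0,\qquad\tau\to\infty,\qquad\dot\tau\sim\frac{\eta\varpi(\tau)}{2\sqrt\tau}.$$

*Proof.* Constants in this proof are independent of $\varepsilon$ and $\eta$. On $\mathcal M$, the Hessian of $F^\circ$ vanishes on tangent vectors and maps normal vectors to normal vectors. Taylor expansion therefore gives
$$\dot n\le-cn+C\eta N+C|e|,\qquad \tfrac d{dt}\pi(q)=-\eta\operatorname{grad}_{\mathcal M}E+O(n^2+\eta nN+|e|),$$
where $N$ is the $C^2$ norm of $\tilde E$ between $q$ and $\pi(q)$.

After a time $C\log(1/\eta)$ we have $n\le C\eta$. Meanwhile $\pi(q)$ moves by $O(\varepsilon+\eta\log(1/\eta))$. At that time, for a large constant $C'$,
$$n<C'\eta\varpi,\qquad|\xi|<r(\tau),\qquad\varpi^{-1}<10+t,\qquad \tau>3-r_0 .$$

While these inequalities hold, $n$ is much smaller than $r(\tau)$. So $N\le C\varpi$, and also $|e|\le\eta^2\varpi^2$. It follows that
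$$\dot\tau=\frac{\eta\varpi}{2\sqrt\tau}\big(1+O(r+\eta\sqrt\tau\,\varpi)\big),\qquad\dot\xi=-2\eta\varpi\xi+O(\eta^2\varpi^2).$$
In particular $\dot\tau>0$ and $\frac d{dt}\varpi^{-1}\le\eta$, so the last two inequalities persist. At equality in the first or second inequality we would have, respectively,
$$\tfrac d{dt}(n-C'\eta\varpi)\le(C-cC')\eta\varpi+O(\eta^2\varpi)<0,$$
$$\tfrac d{dt}(|\xi|-r)\le-2\eta\varpi r(1-\tau^{-3/2})+O(\eta^2\varpi^2)<0 .$$
So all four inequalities persist, and the conclusions follow. ∎

A lap around $\Gamma$ takes time of order $\sqrt\tau e^{\sqrt\tau}/\eta$, while the elapsed time $t$ is of order $\tau e^{\sqrt\tau}/\eta$. The speed is asymptotically constant during a lap. This gives the following property.

**(L)** Lap durations tend to infinity and are $o(t)$. Each late lap contains two time intervals, called its *$\pm$ passages*, during which $|p-p_\pm|<\delta_0$. Their shares of the lap are within $2\delta_0$ of $\theta_\pm$.

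## 5. Capture of the other neurons

Whenever the total mass is at most $9$, formula (4) gives
$$\|H_t\|_{C^1}\le C_0,\qquad\nabla H_t=\varepsilon\Lambda\big(\psi'(X_1)e_1-\psi'(X_2)e_2\big)+V_t,\qquad\operatorname{Lip}V_t\le C_0. \tag{6}$$
The constant **$C_0$ does not depend on $\Lambda$**, because we may assume $\varepsilon\Lambda\le1$. The *slab* of a positive neuron is $\{|X_1|<1\}$, and that of a negative neuron is $\{|X_2|<1\}$.

Call a symmetric configuration *admissible* if $\alpha_\pm\le2$ and $u,v\in Q$. Put $A_\pm=1-\alpha_\pm$, and define the wind $W=\ell-\alpha_+u-\alpha_-v$.

Expand the kernels about the four axis directions. The first-order terms of a mirror pair sum to a linear function, since $k'$ is odd. Hence
$$H^q=A_+k(x_1)-A_-k(x_2)+\varepsilon W\cdot y+\varepsilon^2B(\omega/\varepsilon)+\mathcal E. \tag{7}$$
The remainder $\mathcal E$ is even in $x_1$ and in $x_2$. It is $O(\varepsilon^2)$ in $C^1$ and $O(\varepsilon)$ in $C^2$. On any fixed set $\{|y|\ge c\}$ it is $O(\varepsilon^2)$ in $C^2$, because the kernels are smooth there. These bounds give, uniformly,
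$$\partial_{x_j}\mathcal E/x_j=O(\varepsilon),\qquad |y|\,\partial_{x_j}\mathcal E/x_j=o(\varepsilon).$$

Call a time *regular* if $\|H_t-H^q\|_{C^2}\le\varepsilon^4$ for some admissible $q$. In this section all times are assumed regular.

We discuss positive trajectories in $\{X_1\ge1\}$. Reflection covers $\{X_1\le-1\}$. For negative trajectories, the substitution $(x_1,x_2,y,H)\mapsto(x_2,x_1,-y,-H)$ preserves the form of (7) and exchanges the subscripts $\pm$. The position of the small term $J$ does not matter below.

**Ratios.** For $x_j\ge\varepsilon$, equations (5) and (7) give
$$x_j\frac d{dt}\frac{y_i}{x_j}=\varepsilon(W_i+\partial_{Y_i}B)-\beta_jy_i+o(\varepsilon), \tag{8}$$
where $\beta_1\ge A_+k'(x_1)/x_1$ and $\beta_2\le-A_-k'(x_2)/x_2$.

**Invariant sets.** By symmetry, the $j$th component of $V_t$ is at most $2C_0|x_j|+\varepsilon^4$ in absolute value. So by (6), the set $\{X_1\ge1\}$ is forward invariant. Also $|X_2|$ decreases at speed at least $1$ while it lies in $[\frac12,2]$.

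Suppose $X_1\ge1$ and $|X_2|\le\frac12$. At $Y_i=R$, property (B1) and the bound $|W_i|\le5R$ give
$$\dot Y_i\le5R-10R+R+o(1)<0 .$$
The case $Y_i=-R$ is the same. So each of the six inequalities $\pm Y_i\le R$ persists once it holds. In particular the *trap*
$$\mathcal T=\{X_1\ge1,\ |X_2|\le\tfrac12,\ Y\in Q\}$$
is forward invariant.

In the coordinates $(X_2,Y)$ the trap is convex. Up to an error $O(\varepsilon)$ in the Lipschitz norm, the vector field on it is
$$\dot X_2=-\big(\Lambda+A_++\tfrac2\pi A_-\big)X_2,\qquad\dot Y=\nabla B_+(Y)+W-A_+Y. \tag{9}$$

**Lemma 5 (early capture).** Suppose $\alpha_\pm\le\frac12$ on $[t',t]$. Then any two positive trajectories lying in $\{X_1\ge1\}$ at time $t'$ are within $Ce^{-c(t-t')}$ of each other at time $t$.

*Proof.* While $|X_2|\ge\frac12$, equations (5) and (7) give $\frac d{dt}\log|x_2/x_1|\le-\frac2\pi+O(\varepsilon)$. So $|X_2|\le\frac12$ after a bounded time.

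Now $|W_i|\le2R$, whereas $b'(Y_i)+Y_i/\pi\ge6R$ for $Y_i\ge R$. By (8), the ratio $y_i/x_1$ decreases at a fixed positive rate while $Y_i\ge R$. This ratio is at most $1/\varepsilon$. The same argument applies to $-Y_i$, so both trajectories enter $\mathcal T$ in bounded time.

There (9) is uniformly contracting, because $A_+\ge\frac12$ and $\nabla^2B_+\le\frac14I$. ∎

**Lemma 6 (late capture).** Let $q(t)$ be as in Lemma 4. Suppose its directions $\omega_j(t)$ are trajectories and $\|H_t-H^{q(t)}\|_{C^2}\le\varepsilon^4/2$. Fix $\theta>0$. If $t-t'\ge\theta t$, then every positive trajectory lying in $\{X_1\ge1\}$ at time $t'$ satisfies
$$|\omega(t)-\omega_1(t)|\le C_\theta e^{-c(t-t')}.$$
The corresponding statement holds for the other three clusters.

*Proof.* After a bounded time, $H_t$ is $\varepsilon^4$-close to $H^{\pi(q(t))}$. We may then use (8) and (9) with $A_\pm=O(\varepsilon^2)$ and $W=W(p)+O(\varepsilon)$. By (3), for some fixed $c_1>0$, each $W_i$ is at least $2c_1$ during one passage and at most $-2c_1$ during the other. By (L), we may assume that passages are as long as needed.

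*Step 1: reaching $|X_2|\le\frac12$.* Suppose $X_2\ge2$ throughout a passage with $W_1\ge2c_1$. Then $\partial_YB=0$.

By (8), $y_1/x_1$ increases at rate at least $c_1\varepsilon$ while $y_1\le0$. So $y_1$ becomes nonnegative in bounded time and stays so. After that, $y_1/x_2$ increases at rate at least $c_1\varepsilon$. This is impossible in a long passage, since $y_1/x_2\le1/\varepsilon$.

The case $X_2\le-2$ is identical. So the trajectory reaches $|X_2|\le2$, and then $|X_2|\le\frac12$.

*Step 2: entering the trap.* While $Y_i\ge R$ we have $\partial_{Y_i}B\le0$. In a passage with $W_i\le-2c_1$, the bounded ratio $y_i/x_1$ therefore decreases at rate at least $c_1\varepsilon$ until $Y_i\le R$. The other passage enforces $Y_i\ge-R$. So the trajectory is in $\mathcal T$ after one more lap.

*Step 3: contraction.* In this step $o(1)$ denotes quantities that are small when $\delta_0$ and $\varepsilon$ are small. During a $+$ passage, the field (9) is $o(1)$-close in the Lipschitz norm to the gradient of
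$$G=B_+(Y)+W(p_+)\cdot Y-\tfrac\Lambda2X_2^2 .$$
By (B3), the only critical point of $G$ in $\mathcal T$ is its maximum. Outside a small neighbourhood of this point, $G$ increases at a fixed positive rate along trajectories. So after a bounded time, $\omega$ and $\omega_1$ are $o(1)$-close to the maximum and remain so during the passage. By (B4), their distance then contracts at rate $\kappa-o(1)$.

During the $-$ passage, (B4) bounds the expansion rate by $\kappa+o(1)$, as long as the distance in the coordinates $(X_2,Y)$ is below $\delta_0$. During the rest of the lap, (B1) bounds the rate by $1$.

Consider a lap of duration $T'$ that begins with a $+$ passage. It multiplies the distance by at most
$$C\exp\big[(-\kappa\theta_++\kappa\theta_-+o(1))T'\big]\le Ce^{-cT'},$$
since $\theta_+>\theta_-$. The same bound applies at all times in the lap after the $+$ passage. This justifies the assumption that the distance stays below $\delta_0$.

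For negative trajectories, begin the lap with the $-$ passage. The mean rate is then
$$\frac{\kappa\theta_+}{1+\kappa}-\frac{\kappa\theta_-}{1-\kappa}+o(1)=-\frac{\kappa^2}{(1-\kappa)(2+\kappa)}+o(1)<0 .$$

Steps 1 and 2 and the incomplete laps at both ends use a bounded number of laps. By (L) they take time $o(t)$ and cost a factor $e^{o(t)}$. Since $t-t'\ge\theta t$, the lemma follows. ∎

## 6. Proof of Theorem 1(a)

By uniqueness, the infinite-width solution is symmetric under the reflections in $x_1$ and $x_2$. Split the positive neurons by the sign of $x_1$, and the negative neurons by the sign of $x_2$. This gives four groups $\nu_t^j$.

Let $\alpha_j(t)$ be the masses of the groups. Let $\omega_j(t)$ be the trajectories, with the corresponding signs, that start at $e_1,-e_1,e_2,-e_2$. These define a symmetric configuration $q(t)$. Put
$$D_j=\int|\omega-\omega_j|\,d\nu_t^j,\qquad D=\sum_jD_j .$$
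Then $\|H_t-H^{q(t)}\|_{C^2}\le CD$, and while the masses are bounded,
$$\dot\omega_j=s_j\nabla H^q(\omega_j)+O(D),\qquad\dot\alpha_j=2s_j\alpha_jH^q(\omega_j)+O(\alpha_jD+D_j). \tag{10}$$

Let $[0,T)$ be the maximal interval on which
$$\alpha_j<2,\qquad D(t)<\delta(1+t)^{-2}. \tag{11}$$
Choose $\delta$ so small that (11) implies $\|H_t-H^q\|_{C^2}\le\varepsilon^4/4$. Require also that, for masses in $[\frac12,2]$, the errors in (10) satisfy the bound of Lemma 4 from any later time origin. The traps keep $q$ admissible, so all times in $[0,T)$ are regular. We work on this interval until we show $T=\infty$.

### Growth of the clusters

Constants in this subsection are independent of $\varepsilon$. By (7), (9) and (10),
$$\dot\alpha_\pm=2\alpha_\pm\big(A_\pm-\tfrac2\pi A_\mp+O(\varepsilon^2)\big)+O(D), \tag{12}$$
$$\dot u=\nabla B_+(u)+\ell-u-\alpha_-v+O(\varepsilon),\qquad\dot v=\nabla B_-(v)+\ell-v-\alpha_+u+O(\varepsilon).$$

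Let $t_1$ be the first time at which $\min\alpha_\pm=\frac1{10}$, with $t_1=\infty$ if there is none. Put $t_2=t_1+\varepsilon^{-1/2}$.

Since $\frac12<\frac2\pi\cdot\frac9{10}$, equation (12) gives $\alpha_\pm\le\frac12$ up to time $t_1$. Applying (12) to the smaller and to the larger mass gives, for $t\ge t_1$,
$$\alpha_\pm\le1+C\varepsilon^2,\qquad|A_\pm|\le Ce^{-c(t-t_1)}+C\varepsilon^2 .$$

Let $N_1$ be the Euclidean norm of the planar parts of $(u,v)$, and let $N_2=|(u_\zeta-\zeta_0,\,v_\zeta-\zeta_0)|$. Initially $N_1=0$. While $N_1$ is small, (B5) gives
$$\dot N_1\le-\tfrac12(A_++A_-)N_1+C\varepsilon,\qquad\dot N_2\le-cN_2+C(|A_+|+|A_-|+\varepsilon).$$
So $N_1=O(\varepsilon)$ up to $t_1$, and $N_1=O(\sqrt\varepsilon)$ up to $t_2$. At time $t_2$ we also have $N_2=O(\varepsilon)$ and $A_\pm=O(\varepsilon^2)$. Thus
$$q(t_2)=q_\varepsilon(0)+O(\sqrt\varepsilon),$$
and Lemmas 4 and 6 apply from time $t_2$.

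### The clusters stay concentrated

We claim that, with constants independent of $\lambda$,
$$D_j(t)\le C\alpha_j(t)e^{-ct}. \tag{13}$$

First consider neurons that are still in their slab at time $t/2$. They have been there since time $0$. By (6) and exact symmetry, the coordinate normal to the slab grows at exponential rate at least $\Lambda/2$. So these neurons initially form a fraction at most $Ce^{-\Lambda t/4}$ of their group.

Each mass changes by a factor between $e^{-2C_0t}$ and $e^{2C_0t}$. At time $t$, these neurons therefore carry a fraction at most $Ce^{(4C_0-\Lambda/4)t}\le Ce^{-t}$ of the group's mass.

Every other neuron is within $Ce^{-ct}$ of $\omega_j(t)$. To see this, fix a small $\theta>0$ and distinguish two cases.

- If $t_2\le(1-\theta)t$, apply Lemma 6 from time $(1-\theta)t$.
- Otherwise, apply Lemma 5 from time $t/2$ until $\min(t,t_1)$. The remaining time is at most $\theta t+\varepsilon^{-1/2}$, during which distances grow at a bounded exponential rate. For small $\theta$ the contraction dominates.

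This proves (13). Consequently
$$D(t)\le C\min(1,\lambda^2e^{2C_0t})\,e^{-ct}\le\tfrac12\delta(1+t)^{-2}$$
for all sufficiently small $\lambda$. Together with $\alpha_\pm\le1+C\varepsilon^2$, this shows that $T=\infty$.

### Conclusion

If $t_1$ were infinite, then (10) and (13) would give
$$\tfrac d{dt}\log(\alpha_+\alpha_-)\ge2\big(1-\tfrac2\pi\big)-O(\varepsilon^2)-Ce^{-ct}.$$
This contradicts $\alpha_\pm\le\frac12$, so $t_1<\infty$.

By Lemma 4 and (13), the limit points of the solution are exactly the configurations $q_\varepsilon(p)$ with $p\in\Gamma$. Hence $\mathcal R(t)\to\rho$.

The odd part of $H^q$ is exactly $\varepsilon W\cdot y$. By (3), it takes different values on $I_+$ and $I_-$. So $f_t$ does not converge in $L^2$. In particular it does not converge to $f^*$, and therefore $\rho>0$. ∎

## 7. Proof of Theorem 1(b)

A random finite network is not symmetric. We must therefore show separately that neurons do not linger in their slabs. Let $\Omega_i(t)$ be the event that, throughout $[0,t]$, neuron $i$ is in its slab and the total mass is at most $9$.

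**Lemma 7.** Condition on all signs and initial masses, and suppose these masses are at most $m^{-1/2}$. For large $m$ and $t\le t_m:=\lceil4\Lambda^{-1}\log m\rceil$,
$$\mathbb P(\Omega_i(t))\le Ce^{-\Lambda t/2}.$$

*Proof.* Suppose neuron $i$ is positive; the negative case is the same. Write its initial direction as $(x,\sqrt{1-x^2}\,\bar\omega)$. Condition also on $\bar\omega$ and on all other neurons. Then $x$ has a bounded density.

Compare two values of $x$, at distance $h$, for both of which $\Omega_i(t)$ holds. Mark the second solution by primes, and put
$$S=\sum_{l=1}^m\big(\alpha_l|\omega_l-\omega_l'|+|\alpha_l-\alpha_l'|\big).$$
We have $\|H-H'\|_{C^1}\le CS$ with an absolute constant. By (2), (6) and $|\psi''|\le1$, it follows that $\dot S\le(\Lambda+C_1)S$, where $C_1$ is independent of $\Lambda$. Hence
$$S(s)\le2hm^{-1/2}e^{(\Lambda+C_1)s},\qquad s\le t .$$

For neuron $i$, let $d_1=|x_1-x_1'|$ and $d_2=|(x_2,y)-(x_2',y')|$. Inside the slab $\psi''(X_1)=1$, and everywhere $-\psi''(X_2)\le\frac14$. Therefore
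$$\dot d_1\ge\Lambda d_1-C_0(d_1+d_2)-CS,\qquad\dot d_2\le\tfrac\Lambda4d_2+C_0(d_1+d_2)+CS .$$

The difference $d=d_1-d_2$ satisfies $d(0)\ge h/2$ and $\dot d\ge(\Lambda-2C_0)d-CS$. Thus
$$d(t)\ge he^{(\Lambda-2C_0)t}\Big(\tfrac12-Cm^{-1/2}e^{(C_1+2C_0)t}\Big).$$
Take $\Lambda\ge16(C_1+2C_0)$. For $t\le t_m$ and large $m$, the bracket is at least $\frac14$. Since $d\le2$, we obtain $h\le8e^{-\Lambda t/2}$. This bounds the diameter of the set of values of $x$ for which $\Omega_i(t)$ holds. ∎

The mass hypothesis of Lemma 7 holds with probability tending to one. A union bound then shows that, with probability $1-O(1/m)$, none of the events $\Omega_i(t_m)$ occurs. For earlier integer times we use Markov's inequality. So for any fixed $n_0$, with probability at least $1-Ce^{-\Lambda n_0/4}-o(1)$ as $m\to\infty$,
$$\sum_i\alpha_i(0)\,\mathbf 1_{\Omega_i(n)}\le e^{-\Lambda n/4}\qquad\text{for all integers }n\ge n_0. \tag{14}$$

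Assign each neuron to one of four groups, according to its sign and the side on which it is first outside its slab. Assign neurons that never leave to either group of their sign. Define $q(t)$ and $D(t)$ as in Section 6. The configuration need not be symmetric, but (10) still holds.

Fix $\lambda$, and let $t_3=2n_0+2$ be large, with $t_3\ge2t_2$. On bounded time intervals, the finite-width potential converges in probability in $C^2$ to the infinite-width potential. A neuron that starts a fixed distance from the middle of its slab therefore leaves on the same side in both systems. Hence the group measures, $q$ and $D$ converge uniformly on $[0,t_3]$.

So, with probability tending to one, (11) holds on $[0,t_3]$, all these times are regular, and $q(t_2)$ satisfies the hypothesis of Lemma 4.

Assume these events and (14). As long as (11) continues to hold, Lemma 4 keeps $q(t)$ close to the surface $\mathcal M$ of symmetric configurations. For large $t_3$, the later times are therefore regular and the group masses stay near $1$.

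For $t\ge t_3$, apply Lemma 6 to the neurons outside their slabs at time $t/2$, and apply (14) to the others. This gives
$$D(t)\le Ce^{-ct}+2e^{2C_0t}e^{-\Lambda\lfloor t/2\rfloor/4}.$$
The constants do not depend on $m$ or $t_3$. For large $t_3$ the right side is at most $\frac12\delta(1+t)^{-2}$, so (11) holds forever. Lemma 4 now gives $\mathcal R(t)\to\rho$.

Letting $m\to\infty$ and then $n_0\to\infty$ completes the proof. ∎

## 8. Proof of Theorem 2

Include $|w|^2$ as a coordinate of $\Phi$ and absorb the penalty into $L$. Under either hypothesis, the second moment is bounded by some $M$.

Put $G_t(w)=\nabla L(\int\Phi\,d\mu_t)\cdot\Phi(w)$. Particles follow $\dot w=-\nabla G_t(w)$, and
$$-\tfrac d{dt}\mathcal F(\mu_t)=I(t):=\int|\nabla G_t|^2d\mu_t .$$
Let $\mathcal F_\infty=\lim\mathcal F(\mu_t)$.

**Convergence.** The integral of $(\Phi,|\nabla G_t|^2)$ lies in the convex hull of the range of this map. By Carathéodory's theorem and homogeneity, it equals
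$$\sum_{l=1}^N\big(\Phi(w_l),|\nabla G_t(w_l)|^2\big)$$
for some $\mathbf w=(w_1,\dots,w_N)$, where $N$ does not depend on $t$. Define $F_N(\mathbf w)=L(\sum_l\Phi(w_l))$. Then
$$|\mathbf w|^2\le M,\qquad F_N(\mathbf w)=\mathcal F(\mu_t),\qquad|\nabla F_N(\mathbf w)|^2=I(t).$$

The function $F_N$ is $C^1$ and subanalytic. The Łojasiewicz inequality [12] and compactness give $\beta\in(\frac12,1)$ such that
$$|F_N-\mathcal F_\infty|^\beta\le C|\nabla F_N|$$
at all points of this ball where $F_N$ is close to $\mathcal F_\infty$. Hence $(\mathcal F(\mu_t)-\mathcal F_\infty)^\beta\le C\sqrt{I(t)}$ for large $t$.

Integration gives $\mathcal F(\mu_t)-\mathcal F_\infty=O(t^{-1/(2\beta-1)})=O(1/t)$ and $\int_0^\infty\sqrt I\,dt<\infty$. So $\mu_t$ has finite $W_2$-length and converges to some $\mu_\infty$.

**Optimality.** On the unit sphere we have $\|\partial_tG_t\|_\infty\le C\sqrt{I(t)}$, which is integrable. Along a particle with direction $\omega=w/|w|$,
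$$\tfrac d{dt}G_t(\omega)\le\|\partial_tG_t\|_\infty,\qquad\tfrac d{dt}\log|w|=-2G_t(\omega).$$

We finish with the escape argument of [4]. Suppose $G_\infty$ is negative somewhere. Then at a late time there is an open cone whose particles satisfy $G_t(\omega)\le-c$ forever. This cone has positive mass, because the flow maps are homogeneous homeomorphisms. The second moment would then diverge. Hence $G_\infty\ge0$.

The derivative of the second moment tends to $-4\int G_\infty d\mu_\infty$, so this integral is zero. By convexity, every $\mu$ satisfies
$$\mathcal F(\mu)\ge\mathcal F(\mu_\infty)+\int G_\infty\,d(\mu-\mu_\infty)\ge\mathcal F(\mu_\infty).\qquad∎$$

## References

1. P.-A. Absil, R. Mahony, B. Andrews. Convergence of the iterates of descent methods for analytic cost functions. *SIAM J. Optim.* 16 (2005).
2. F. Bach, L. Chizat. Gradient descent on infinitely wide neural networks: global convergence and generalization. *Proc. ICM 2022*, vol. 7, 5398–5419.
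3. E. Boursier, N. Flammarion. Early alignment in two-layer networks training is a two-edged sword. *JMLR* 26 (2025).
4. L. Chizat, F. Bach. On the global convergence of gradient descent for over-parameterized models using optimal transport. *NeurIPS* 2018.
5. L. Chizat, F. Bach. Implicit bias of gradient descent for wide two-layer neural networks trained with the logistic loss. *COLT* 2020.
6. L. Chizat, M. Colombo, R. Colombo, X. Fernández-Real. Quantitative convergence of Wasserstein gradient flows of kernel mean discrepancies. arXiv:2603.01977.
7. Y. Cho, L. Saul. Kernel methods for deep learning. *NeurIPS* 2009.
8. T. Do, A. Jentzen, A. Riekert. Non-convergence to the optimal risk for Adam and stochastic gradient descent optimization in the training of deep neural networks. arXiv:2503.01660.
9. H. Groemer. *Geometric Applications of Fourier Series and Spherical Harmonics*. Cambridge University Press, 1996, §3.4.
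10. N. Isobe. A convergence result of a continuous model of deep learning via a Łojasiewicz–Simon inequality. arXiv:2311.15365.
11. A. Jentzen, A. Riekert. Non-convergence to global minimizers for Adam and stochastic gradient descent optimization and constructions of local minimizers in the training of artificial neural networks. arXiv:2402.05155.
12. J. Bolte, A. Daniilidis, A. Lewis. The Łojasiewicz inequality for nonsmooth subanalytic functions with applications to subgradient dynamical systems. *SIAM J. Optim.* 17 (2007).
13. H. Maennel, O. Bousquet, S. Gelly. Gradient descent quantizes ReLU network features. arXiv:1803.08367.
14. R. Palais. Extending diffeomorphisms. *Proc. Amer. Math. Soc.* 11 (1960).
15. R. Petit, C. Poon, G. Peyré. On the global convergence of gradient flow for wide shallow models beyond homogeneous nonlinearities. arXiv:2605.10775.
16. I. Safran, O. Shamir. Spurious local minima are common in two-layer ReLU neural networks. *ICML* 2018.
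17. X. Wang, Z. Jiang, Z. Li, M. Liu, Y. Wang, J. Yang. Convergence and global optimality of Wasserstein–Fisher–Rao descent for Gaussian mixtures. arXiv:2611.14428.
18. S. Wojtowytsch. On the convergence of gradient descent training for two-layer ReLU-networks in the mean field regime. arXiv:2005.13530.
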